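# The Penrose Inequality from a Single Deformation of the Metric

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a short proof of the Riemannian Penrose inequality in dimension three, for any number of black holes. It implies both Penrose inequalities in Bray's thesis, without the conditions on isoperimetric surfaces assumed there. We solve one nondegenerate elliptic equation and use the solution to write down a new metric. This metric still has nonnegative scalar curvature, and its mass has dropped by the Penrose bound, up to an arbitrarily small error. One application of the positive mass theorem completes the proof.

# 1 Introduction

At a moment of time symmetry, an isolated gravitating system is described by an asymptotically flat Riemannian 3-manifold. Scalar curvature measures its energy density, its total mass $m$ is read off at infinity, and its black holes are bounded by outermost minimal spheres, called horizons. The positive mass theorem says that nonnegative energy density forces $m\ge0$. Penrose [P] argued from cosmic censorship that horizons of total area $A$ should force $m\ge\sqrt{A/16\pi}$.

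Bray's thesis [B1] proves inequalities of this kind for two classes of manifolds that are Schwarzschild at infinity. Its Theorem 1 gives $m\ge\sqrt{A/16\pi}$ for one horizon, provided that isoperimetric surfaces can be chosen connected. Its Theorem 2 gives
$$m\ge\Big(\sum_i (A_i/16\pi)^{3/2}\Big)^{1/3}$$
for horizons of areas $A_i$, provided that the minimizers of a related functional can be chosen with disjoint components. We prove both theorems with neither proviso. The volume comparison theorems of [B1] are a separate subject and are not treated here.

## 1.1 Earlier Proofs

Geroch [G] and Jang and Wald [JW] proposed using the monotonicity of the Hawking mass under inverse mean curvature flow. Huisken and Ilmanen [HI] carried this out by building a theory of weak flows with jumps. Agostiniani, Mantegazza, Mazzieri and Oronzio [AMMO] later replaced the flow by $p$-harmonic functions with $p\to1$, an approximation due to Moser [M]. These proofs do not need the positive mass theorem. However, they apply the Gauss–Bonnet theorem to connected surfaces, so they see only one black hole.

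The inequality for the total area is due to Bray [B2]. He constructs a conformal flow of metrics driven by moving minimal surfaces, applies the positive mass theorem at every time, and proves that the flow converges to a Schwarzschild metric. The extensions [BL], [BZ] and [O1] follow the same plan.

Our statement is thus known, and the contribution is the proof. It needs no weak flow, no degenerate equation, no minimizing surfaces and no control on the topology of level sets. Its inputs are classical elliptic theory and the positive mass theorem, which [B1] and [B2] also use. Minimal surface theory enters only in the standard fact that outermost horizons minimize area.

Several ingredients are borrowed. Our equation is a scale-invariant variant of the elliptic regularization in [HI], and our gradient estimate and blow-down argument are modelled on theirs. Recovering area as a limit of fluxes parallels the limit of $p$-capacities in [AMMO]. Stretching a metric along a gradient and then changing it conformally goes back to Schoen and Yau [SY2]. That idea is used in [BK], [BDKS] and [O2] to reduce spacetime Penrose inequalities to the Riemannian one. To our knowledge, the deformation in Theorem 3, which reduces the Riemannian inequality to the positive mass theorem, is new.

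## 1.2 The Schwarzschild Metric

This section is motivation only. In terms of the area radius $\rho$, the Schwarzschild metric of mass $m$ is
$$(1+\beta)\,d\rho^2+\rho^2g_{S^2},\qquad \beta=\frac{2m}{\rho-2m}.$$
Multiply the radial part by $1+\beta$, and then multiply the whole metric by $(1+\beta)^{-2}$. The result is $d\rho^2+(\rho-2m)^2g_{S^2}$, which is flat. The operation has removed exactly the mass of the black hole.

In a general manifold, one can replace the round spheres by a smooth inverse mean curvature flow, and the same operation then preserves nonnegative scalar curvature. Since that flow need not exist, we use the level sets of a smooth function instead. Letting $|\nabla u|\to\infty$ formally in equations (1) and (5) below recovers the flow and the operation just described.

# 2 The Penrose Inequality

**Definition.** An *exterior manifold* is a smooth, connected, complete Riemannian 3-manifold $(M,g)$ with compact nonempty boundary and integrable scalar curvature $R$, with the following behavior at infinity. Outside a compact set, $M$ is diffeomorphic to $\mathbf R^3$ minus a ball, and for some $\gamma\in(\frac12,1]$,
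$$\partial^k(g_{ij}-\delta_{ij})=O(r^{-\gamma-k})\quad\text{for all }k\ge0,\qquad r=|x|.$$
Its mass is
$$m=\lim_{s\to\infty}\frac1{16\pi}\int_{r=s}\sum_{i,j}(g_{ij,i}-g_{ii,j})\frac{x^j}{r}.$$
Its *enclosing area* $A$ is the infimum of the area of $\partial\Omega\setminus\partial M$ over smooth compact regions $\Omega$ containing a neighborhood of $\partial M$.

The mean curvature $H$ of $\partial M$ is the divergence of the unit normal pointing into $M$. We use the following result [SY1, SY2, W], in its version with boundary [GHHP, He].

**The Positive Mass Theorem.** *An exterior manifold with $R\ge0$, and with $H<0$ on $\partial M$, has $m\ge0$.*

Orientability is no restriction, since the theorem holds for each end of the orientable double cover.

**Theorem 1.** *An exterior manifold with $R\ge0$, and with $H\le0$ on $\partial M$, has $m\ge\sqrt{A/16\pi}$.*

**Corollary 2.** *Let $(M^3,g)$ be complete, with $R\ge0$, and isometric outside a compact set to the end of the Schwarzschild metric of mass $m$. If its outermost minimal spheres have areas $A_i$, then*
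$$m\ \ge\ \Big(\sum_i\frac{A_i}{16\pi}\Big)^{1/2}\ \ge\ \Big(\sum_i\Big(\frac{A_i}{16\pi}\Big)^{3/2}\Big)^{1/3}.$$

*Proof.* By [HI, Lemma 4.1], the region outside all compact minimal surfaces has as its metric completion a manifold whose boundary consists of minimal spheres and minimizes area in its homology class. The outermost minimal spheres are components of this boundary. So this is an exterior manifold with $H=0$ and $A\ge\sum A_i$, and Theorem 1 gives the first inequality. The second holds because the $\ell^{3/2}$ norm is at most the $\ell^1$ norm. $\Box$

Corollary 2 contains Theorems 1 and 2 and Conjecture 1 of [B1]. The rest of the paper proves Theorem 1.

## 2.1 Level Set Techniques

We study positive solutions of
$$\operatorname{div}\frac{\nabla u}{u^2W}=0,\qquad W=\sqrt{1+|\nabla u|^2}.\tag{1}$$
In nondivergence form this is
$$\Delta u-W^{-2}\nabla^2u(\nabla u,\nabla u)=2|\nabla u|^2/u,$$
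which is uniformly elliptic wherever $\nabla u$ is bounded.

Where $\nabla u\ne0$, put
$$p=|\nabla u|,\qquad q=p/u,\qquad \nu=\nabla u/p.$$
A subscript $\nu$ denotes differentiation along $\nu$. Let $\Sigma$ be the level set through the point under consideration, with Gauss curvature $K$, second fundamental form $\Pi$, trace-free part $\Pi^\circ$ and mean curvature $H=\operatorname{div}\nu$. Equation (1) says that
$$\Big(\log\frac pW\Big)_\nu=\frac{p_\nu}{pW^2}=2q-H.\tag{2}$$

As the value of $u$ increases, the level sets move with normal speed $L=1/p$. The usual formula for the variation of mean curvature gives
$$H_\nu=-\frac{\Delta_\Sigma L}{L}-|\Pi|^2-\operatorname{Ric}(\nu,\nu).\tag{3}$$
Combining this with the Gauss equation $2K=R-2\operatorname{Ric}(\nu,\nu)+H^2-|\Pi|^2$, we get
$$R=\Big(2K-2\frac{\Delta_\Sigma L}{L}\Big)-|\Pi^\circ|^2-\Big(2H_\nu+\frac32H^2\Big).\tag{4}$$
Formulas (3) and (4) do not use (1), and hold in any metric.

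## 2.2 The Deformed Metric

Let $b>0$ be a constant and let $u>b$ solve (1). Define
$$\beta=\frac b{u-b},\qquad N^2=\frac{(1+\beta)W^2}{W^2+\beta},\qquad e^{2f}=\frac1{(1+\beta)^{3/2}N},$$
where $N>0$, and set
$$\hat g=e^{2f}\Big(g+\frac{\beta}{W^2+\beta}\,du\otimes du\Big).\tag{5}$$
This is a smooth metric, even at critical points of $u$. It multiplies lengths along the level sets by $e^f$, and lengths normal to them by $e^fN$. A hat will mark quantities computed in $\hat g$.

**Theorem 3.** *We have $e^{2f}\hat R\ge R$ everywhere. Where $\nabla u\neq0$, the level sets have mean curvature*
$$\hat H=e^{-f}N(H+D),\qquad D=\frac{3\beta q}{2W^2}.$$

*Proof.* On the interior of the critical set of $u$, we have $\hat g=e^{2f}g$ with $f$ locally constant, so $e^{2f}\hat R=R$. By continuity, it is enough to work where $\nabla u\ne0$.

Put $n=\log N$. The two metrics have the same normal lines, and
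$$\hat\nu=e^{-f}N^{-1}\nu,\qquad \hat L=e^fNL.$$
If $S$ is the shape operator of $\Sigma$ in $g$, its shape operator in $\hat g$ is $e^{-f}N^{-1}(S+f_\nu\,\mathrm{Id})$. We compare the three terms of (4) in turn.

*The first term.* On $\Sigma$ the function $\beta$ is constant. So, up to additive constants, $f=-n/2$ and $\log\hat L=\log L+n/2$ there. Also,
$$\nabla^\Sigma n=-\tau\,\nabla^\Sigma\log L,\qquad \tau=\frac{p^2}{W^2}-\frac{p^2}{W^2+\beta}\in[0,1].$$
On a surface, $e^{2f}\hat K=K-\Delta_\Sigma f$ and $e^{2f}\hat\Delta_\Sigma=\Delta_\Sigma$. The terms $\Delta_\Sigma n$ therefore cancel, leaving
$$e^{2f}\Big(2\hat K-2\frac{\hat\Delta_\Sigma\hat L}{\hat L}\Big)
=2K-2\Delta_\Sigma\log L-2\Big(1-\frac\tau2\Big)^2|\nabla^\Sigma\log L|^2
\ \ge\ 2K-2\frac{\Delta_\Sigma L}L.$$

*The second term.* Since $N\ge1$, we have $e^{2f}|\hat\Pi^\circ|^2=N^{-2}|\Pi^\circ|^2\le|\Pi^\circ|^2$.

*The third term.* Put
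$$P=N^2-1=\frac{\beta p^2}{W^2+\beta},\qquad Z=H-2q,\qquad J=H+D.$$
The definitions give
$$1-N^{-2}=\frac{b\,p^2}{uW^2},\qquad N^2D=\tfrac32(\beta-P)q,\qquad p^2D=P\big(\tfrac32q+D\big).\tag{6}$$
Differentiating the logarithms of $1+\beta$, $W$ and $1-N^{-2}$, and using (2), we find
$$\big(\log(1+\beta)\big)_\nu=-\beta q,\qquad (\log W)_\nu=-p^2Z,\qquad n_\nu=-P\big(Z+\tfrac12q\big).\tag{7}$$
Hence
$$H+2f_\nu=H+\tfrac32\beta q-n_\nu=N^2H+\tfrac32(\beta-P)q=N^2J,$$
which proves $\hat H=e^{-f}NJ$. It also gives $2f_\nu=N^2J-H$, so
$$\begin{aligned}
e^{2f}\Big(2\hat H_{\hat\nu}+\frac32\hat H^2\Big)
&=2J_\nu+2J(n_\nu-f_\nu)+\tfrac32N^2J^2\\
&=2J_\nu+2Jn_\nu+HJ+\tfrac12N^2J^2 .
\end{aligned}$$
Let $E$ be $2H_\nu+\frac32H^2$ minus this expression. We must show that $E\ge0$. Substituting $J=H+D$, $N^2=1+P$ and the formula for $n_\nu$ gives
$$E=-2(D_\nu+HD)-\tfrac12D^2+P\Big(J(2Z+q)-\tfrac12J^2\Big).$$
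Now $D\nu$ is the divergence-free field in (1) multiplied by $\frac{3b(1+\beta)}{2W}$. So (7) and (6) give
$$D_\nu+HD=\operatorname{div}(D\nu)=D(-\beta q+p^2Z)=-\beta qD+P\big(\tfrac32q+D\big)Z.$$
Inserting this and $J=Z+2q+D$, we obtain
$$\begin{aligned}
E&=2\beta qD-\tfrac12D^2+P\Big(\tfrac32Z^2-DZ-qD-\tfrac12D^2\Big)\\
&=\tfrac32P\Big(Z-\tfrac13D\Big)^2+D\Big((2\beta-P)q-\big(\tfrac12+\tfrac23P\big)D\Big).
\end{aligned}$$
By (6), $(\frac12+\frac23P)D\le\frac23N^2D=(\beta-P)q$. Therefore $E\ge\beta qD\ge0$.

Adding the three comparisons proves the theorem. $\Box$

## 2.3 Proof of the Penrose Inequality

The following theorem is proved in sections 2.4 and 2.5. It does not involve the sign of $R$.

**Theorem 4.** *Let $(M,g)$ be an exterior manifold with $H<0$ on $\partial M$. For each constant $u_0>0$ there are a smooth solution $u\ge u_0$ of (1) and a number $c=c(u_0)>0$ such that*

*(a) $u=u_0$ and $\nabla u\ne0$ on $\partial M$;*

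*(b) $\partial^k(u-cr)=o(r^{1-k})$ as $r\to\infty$, for all $k\ge0$;*

*(c) $\liminf_{u_0\to\infty}u_0/c\ge\sqrt{A/4\pi}$.*

*Proof of Theorem 1.* We may assume that $H<0$ on $\partial M$. Indeed, let $\varphi$ be the harmonic function that equals $1$ on $\partial M$ and tends to $0$ at infinity, so that $\partial^k\varphi=O(r^{-1-k})$. For $\epsilon>0$, the metric $(1+\epsilon\varphi)^4g$ has nonnegative scalar curvature, mass $m+O(\epsilon)$ and enclosing area at least $A$. Its boundary has negative mean curvature by the Hopf lemma. It suffices to prove the theorem for these metrics and let $\epsilon\to0$.

Fix $\eta\in(0,1)$. Take $u$ from Theorem 4 and form $\hat g$ with $b=(1-\eta)u_0$. By Theorem 3, $\hat R\ge0$.

On $\partial M$, the normal $\nu$ points into $M$, and we have $\beta\le1/\eta$ and $p/W^2\le\frac12$. Thus $D\le 3/(4\eta u_0)$ there. So $\hat H<0$ on $\partial M$ once $u_0$ is large.

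Next we compute the mass. With $\kappa=c^2/(1+c^2)$, property (b) gives
$$\hat g-g=\frac b{cr}\Big(\kappa\,dr^2-\frac{3+\kappa}2\,\delta\Big)+o(r^{-1}),$$
where the $k$th derivatives of the error are $o(r^{-1-k})$. Each of the tensors $r^{-1}dr^2$ and $r^{-1}\delta$ contributes $\frac12$ to the mass integral. Hence
$$\hat m=m-\frac{b}{4c}(3-\kappa)\le m-\frac b{2c}.$$

Finally, $\hat R$ is integrable. It is nonnegative, it equals $\sum(\hat g_{ij,ij}-\hat g_{ii,jj})+O(r^{-2-2\gamma})$, and the mass integrals of $\hat g$ converge.

So $(M,\hat g)$ is an exterior manifold to which the positive mass theorem applies. It follows that
$$m\ge(1-\eta)\frac{u_0}{2c}.$$
Let $u_0\to\infty$, using (c), and then let $\eta\to0$. $\Box$

## 2.4 Existence of the Solution

Assume from now on that $H<0$ on $\partial M$. Constants $C$ depend only on $(M,g)$. Write $\Omega_s$ for the compact region between $\partial M$ and $\{r=s\}$. Fix a smooth positive function $\varrho$ on $M$ that equals $r$ near infinity.

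We begin with barriers. For $v>0$ with $\nabla v\ne0$, and for $\theta\in[0,1]$, let
$$Q_\theta v=\Delta v-\theta\,\frac{\nabla^2v(\nabla v,\nabla v)}{|\nabla v|^2}-\frac{2|\nabla v|^2}v .$$
Suppose that $Q_\theta v>0$ for all $\theta$ and that $u$ solves (1). Then $v/u$ has no interior local maximum. At such a point a positive multiple of $v$ would touch $u$ from below. This would give $Q_\theta u>0$ there for $\theta=p^2/W^2$, contradicting (1). Likewise, if $Q_\theta v<0$ for all $\theta$, then $u/v$ has no interior local maximum.

For $v_\pm=r\pm\sqrt r$ we compute
$$Q_\theta v_\pm=(1-\theta)v_\pm''+2v_\pm'\Big(\frac1r-\frac{v_\pm'}{v_\pm}\Big)+O(r^{-1-\gamma})=\pm\Big(\frac{3+\theta}4+o(1)\Big)r^{-3/2}.$$
Fix $r_1\ge4$ so that $Q_\theta v_+>0>Q_\theta v_-$ for $r\ge r_1$ and all $\theta$.

Let $d$ be the distance to $\partial M$. Since $H<0$, there is a collar $\{d\le d_0\}$ inside $\Omega_{r_1}$ on which $d$ is smooth and $\Delta d<0$. For $d<d_0$, the function $v_0=1/(d_0-d)$ satisfies
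$$Q_\theta v_0=v_0^2\Delta d-2\theta v_0^3<0.$$

**Lemma 5.** *Let $\lambda=u_0/v_+(r_1)$, $s>r_1$ and $u_0\le\ell\le\lambda v_+(s)$. Let $u$ be a smooth positive solution of (1) on $\Omega_s$, with $u=u_0$ on $\partial M$ and $u=\ell$ on $\{r=s\}$. Then*
$$u_0\le u\le\ell,\qquad u\ge\frac{\ell\, v_+}{v_+(s)}\ \text{ for }r_1\le r\le s,\qquad \varrho\,|\nabla u|\le Cu.$$

*Proof.* The first claim is the maximum principle. The second follows from the barrier $v_+$, since it holds at $r=r_1$ and at $r=s$. Together they give $q\le C/s$ on $\{r=s\}$. The barrier $v_0$ gives $u\le u_0d_0/(d_0-d)$ in the collar, so $q\le1/d_0$ on $\partial M$.

It remains to bound $\varrho q$ at a positive interior maximum. Put $\sigma=\log q$. Since $p_\nu/p=\sigma_\nu+q$, equation (2) reads
$$H=2q-W^{-2}(\sigma_\nu+q).\tag{8}$$
Differentiate along $\nu$. The term in which $W^{-2}$ is differentiated equals $2p^2W^{-4}(\sigma_\nu+q)^2\ge0$, so
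$$H_\nu\ge(2-W^{-2})\,q\sigma_\nu-W^{-2}\nu(\nu\sigma).$$
On $\Sigma$ we have $\log L=-\sigma+\text{const}$, so (3) gives
$$H_\nu\le\Delta_\Sigma\sigma-\tfrac12H^2-\operatorname{Ric}(\nu,\nu).$$
Therefore
$$\tfrac12H^2\le\Delta_\Sigma\sigma+W^{-2}\nu(\nu\sigma)+2q|\sigma_\nu|+|\operatorname{Ric}|.$$
Here $\Delta_\Sigma\sigma=\operatorname{tr}_\Sigma\nabla^2\sigma-H\sigma_\nu$. Also $\nu(\nu\sigma)=\nabla^2\sigma(\nu,\nu)+|\nabla^\Sigma\sigma|^2$, because $\nabla_\nu\nu=\nabla^\Sigma\sigma$.

At a maximum of $\sigma+\log\varrho$ we have $|\nabla\sigma|\le C/\varrho$ and $\nabla^2\sigma\le C\varrho^{-2}g$. Since $|\operatorname{Ric}|\le C\varrho^{-2}$, we get
$$(\varrho H)^2\le C(1+\varrho|H|+\varrho q).$$
By (8), $\varrho q\le\varrho H+C$ at this point. The last two inequalities bound $\varrho|H|$, and hence $\varrho q$. $\Box$

We now solve the boundary value problem of Lemma 5 by the continuity method in $\ell$, starting from the constant solution at $\ell=u_0$.

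The set of $\ell$ for which a solution exists is closed. Lemma 5 bounds the solutions in $C^1$ and away from zero. The Hölder estimate for the gradient [GT, Theorems 13.1 and 13.2] and Schauder theory then bound all higher derivatives.

The set is also open. The linearization of (1) has the form $w\mapsto\operatorname{div}(a\nabla w+wX)$, with $a$ symmetric and positive definite. Its formal adjoint has no zeroth-order term. By the maximum principle and the Fredholm alternative, the linearization is invertible under Dirichlet conditions, so the implicit function theorem applies.

Let $u_s$ be a solution with $\ell=\lambda v_+(s)$. Integrating the gradient bound gives $u_s\le Cu_0$ on $\Omega_{r_1}$. We also have $u_s\le Cu_0v_-$ on $\{r=s\}$. The barrier $v_-$ therefore gives $u_s\le Cu_0v_-$ for $r_1\le r\le s$.

By the same elliptic estimates, a subsequence of the $u_s$ converges smoothly on compact subsets of $M$ as $s\to\infty$. The limit is a solution $u\ge u_0$ with $u=u_0$ on $\partial M$ and
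$$\lambda r\le u\le Cu_0r,\qquad|\nabla u|\le Cu_0\qquad\text{for }r\ge r_1.\tag{9}$$
Since $u$ is not constant, the Hopf lemma gives $\nabla u\neq0$ on $\partial M$. This proves part (a) of Theorem 4.

## 2.5 Spherical Symmetry at Infinity and the Enclosing Area

By (1), the field $\nabla u/(u^2W)$ has the same outward flux $F$ through every surface enclosing $\partial M$. We evaluate $F$ first at infinity and then on the level sets with values close to $u_0$.

*Proof of (b).* Let $s_j\to\infty$. The functions $u(s_jx)/s_j$ solve (1) for rescaled metrics that converge smoothly to $\delta$ on compact subsets of $\mathbf R^3\setminus\{0\}$. By (9) and interior estimates, a subsequence converges smoothly on compact sets to a Euclidean solution $v$. Flux is unchanged by this scaling, so $v$ has flux $F$ through the unit sphere.

Let $c_+=\limsup_{r\to\infty}u/r$, which is positive and finite by (9). Choose points $x_j\to\infty$ along which $u/r\to c_+$, and take $s_j=|x_j|$. Then $v\le c_+|x|$, with equality somewhere on the unit sphere. The function $c_+|x|$ also solves the Euclidean equation, so $v=c_+|x|$ by the strong maximum principle. Computing its flux gives
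$$F=\frac{4\pi}{c_+\sqrt{1+c_+^2}}.$$
The same argument applies to $c_-=\liminf_{r\to\infty} u/r$. The right side is strictly decreasing in $c_+$, so $c_-=c_+$. Call this number $c$. Every limit $v$ now equals $c|x|$, which proves (b). We have also shown that
$$F\le4\pi/c^2.\tag{10}$$

*Proof of (c).* By (9), the set $\{u\le2u_0\}$ lies in $\Omega_{2v_+(r_1)}$. The volume $V$ of the latter region does not depend on $u_0$.

Fix $\eta\in(0,1)$ and let $U=\{u_0<u<(1+\eta)u_0\}$. By Sard's theorem, almost every $t>u_0$ is a regular value of $u$. For such $t$, the surface $\{u=t\}$ encloses $\partial M$. So its area is at least $A$, and the integral of $p/W$ over it equals $t^2F$. Since $p^2/W=W-1/W\ge p-1$, the coarea formula gives
$$\eta(1+\eta)^2u_0^3F\ \ge\ \int_{u_0}^{(1+\eta)u_0}t^2F\,dt\ =\ \int_U\frac{p^2}{W}\ \ge\ \int_U(p-1)\ \ge\ \eta u_0A-V.$$
Together with (10), this yields
$$4\pi\Big(\frac{u_0}c\Big)^2\ge\frac1{(1+\eta)^2}\Big(A-\frac V{\eta u_0}\Big).$$
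Let $u_0\to\infty$ and then $\eta\to0$. This proves (c), and completes the proofs of Theorems 4 and 1. $\Box$

## 2.6 Open Questions

The case of equality, known from [B2], is not part of Theorems 1 and 2 of [B1], and we have not treated it. It would be interesting to recover it from the nonnegative terms discarded in Theorem 3. We also expect that, with different exponents, the construction works in every dimension. We have not proved this.
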